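\documentclass[reqno]{amsproc}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}

\numberwithin{equation}{section}

\begin{document}

\title[Darboux transformations and spectral classes]{Darboux transformations and spectral classes of one-dimensional Dirac and Schr\"odinger operators}
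\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Darboux transformation built from a Weyl solution changes neither the spectrum of a Dirac or Schr\"odinger operator on the line nor the modulus of its reflection coefficient. We show that these two invariants are complete: a potential is a local limit of iterated Darboux transforms of a given one if and only if its spectrum is contained in the given spectrum and its reflection coefficient is not larger in modulus. Nothing is assumed about decay or spectral type. For Schr\"odinger operators which are bounded from below, this proves McKean's conjecture that additions fill out the unimodular spectral class, with the closure taken in $H^{-1}_{\loc}$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the extent to which a Dirac or Schr\"odinger operator on the line is determined by those spectral data that refer neither to a base point nor to a normalization of solutions. For Dirac operators with a strongly singular endpoint, Eckhardt, Kostenko and Teschl \cite{ekt} showed that, under a bounded type condition, the spectral measure fixes the operator up to a gauge transformation. That measure does depend on a normalization, and it is altered by the classical Darboux transformations. Two things survive these transformations: the spectrum and the modulus of the reflection coefficient, which can be defined for every potential by means of Weyl functions \cite{re}. One would like to know whether anything else survives.

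For Schr\"odinger operators which are bounded from below, McKean \cite{mk1} conjectured in 1986 that nothing does. He called a Darboux transformation with a Weyl solution below the spectrum an {\em addition}, and proposed the closure of an orbit under additions as a general notion of invariant manifold for the Korteweg--de Vries equation. His conjecture is that this {\em additive class} is the {\em unimodular spectral class}, which is obtained by fixing the measure class of the two by two spectral weight $dF$ together with $\sqrt{\det dF}$. He verified it in the scattering case, for Hill's equation and for finite-dimensional classes \cite{mk2}; see also \cite{em}. In these cases, as for reflectionless operators with homogeneous spectrum \cite{sy}, the class has explicit coordinates. In general it has none. Already for the harmonic oscillator, the parametrizations in \cite{ckk,mt} only cover decaying perturbations (cf.\ \cite[Section~2]{ge}). I am not aware of an earlier result for arbitrary spectra.

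Our main result, Theorem~\ref{thmMain}, determines the closure of every orbit. It consists of all potentials whose spectrum is contained in the given one and whose reflection coefficient is almost everywhere not larger in modulus. The closure is taken in $L^2_{\loc}$ for Dirac operators and in $H^{-1}_{\loc}$ for Schr\"odinger operators. In particular, every orbit under additions is dense in its unimodular spectral class. When one half-line contributes no essential spectrum, as assumed in \cite{ekt}, only the spectrum survives. For example, every nonnegative Schr\"odinger operator is a limit of operators obtained by additions from the single potential $\E^x$.

The proof changes the spectral data on a bounded interval by a variational argument, keeps them fixed at high energies, and then lets the interval grow. It uses several known ideas. The description of two Weyl functions by the xi function and a splitting of a measure comes from \cite{gs,pr}, the semicontinuity of reflection coefficients from \cite{re}, and the motion of Dirichlet eigenvalues from \cite{gst}. Viewing Darboux matrices as solutions of factorization problems is standard in soliton theory \cite{sw}. The return to potentials relies on Simon's $A$-equation \cite{si}, for whose Dirac version we refer to \cite{gsa}.

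\section{Weyl functions and Darboux transformations}\label{s2}

Two kinds of operators will be treated side by side.

\begin{hypothesis}\label{hyp}
The operator $H$ is of one of the following types.
\begin{itemize}
\item[(D)] $Hf=Jf'+Qf$ in $L^2(\R;\C^2)$, where
\[
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
Q=\begin{pmatrix}q_{\rm sc}&q_{\rm am}\\ q_{\rm am}&-q_{\rm sc}\end{pmatrix},\qquad q_{\rm sc},\,q_{\rm am}\in L^2_{\loc}(\R;\R).
\]
\item[(S)] $Hf=-f''+Vf$ in $L^2(\R)$, where $V\in L^1_{\loc}(\R;\R)$ and the minimal operator is bounded from below.
\end{itemize}
\end{hypothesis}

Both endpoints are then in the limit point case (see \cite[Theorem~6.8]{wdl} and \cite{ha}). Convergence of potentials always means convergence in $L^2_{\loc}$ in case~(D) and in $H^{-1}_{\loc}$ in case~(S). For $z\notin\sigma(H)$, let $\psi_\pm(z,\cdot\,)$ be a nontrivial solution of $Hf=zf$ which is square integrable near $\pm\infty$. In case~(S) we identify a solution $f$ with the vector $(f,f')$.

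The {\em Darboux transformations} of $H$ are the following. In case~(S) they are McKean's additions
\begin{align}
V\mapsto V-2p',\qquad p=\psi_\pm'(E,\cdot\,)/\psi_\pm(E,\cdot\,),\quad E<\inf\sigma(H).
\end{align}
The new operator is again of type~(S), it has the same spectrum, and its Weyl solutions arise from the old ones upon multiplication with
\begin{align}\label{eqnAdd}
\begin{pmatrix}-p&1\\ p^2+E-z&-p\end{pmatrix};
\end{align}
see \cite{de,gst,mk1}. In case~(D), choose $\zeta$ in the upper half-plane $\C^+$ and a sign, let $N(x)$ be the real matrix with $N(x)\psi_\pm(\zeta,x)=\zeta\psi_\pm(\zeta,x)$, and set
\begin{align}
Q\mapsto Q-N-N^\top+2\re(\zeta)I.
\end{align}
Here the new Weyl solutions arise upon multiplication with $z-N(x)$. Indeed, a direct computation shows that this produces solutions, and their square integrability follows from the Lagrange identity and Schwarz's lemma applied to \eqref{eqnSchur} below.

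We will mostly work with Weyl functions instead of operators. A {\em pair} $m=(m_+,m_-)$ consists of two analytic maps of $\C^+$ into itself, extended to the lower half-plane by symmetry. Convergence of pairs is locally uniform convergence. We put $w_\pm=\pm m_\pm$ and $G=m_++m_-$. The pair of $H$ is defined by requiring that $\psi_\pm(z,0)$ is a multiple of $(1,w_\pm(z))$. For any pair let
\begin{align}
\Pi_+=\frac1G\begin{pmatrix}-w_-&1\\-w_+w_-&w_+\end{pmatrix},\qquad
M=-\frac1{2G}\begin{pmatrix}2&w_++w_-\\ w_++w_-&2w_+w_-\end{pmatrix},
\end{align}
so that $\Pi_+$ and $\Pi_-=I-\Pi_+$ project onto the lines spanned by $(1,w_\pm)$. The Weyl matrix $M$ is a Herglotz--Nevanlinna function, and its measure is McKean's weight $dF$. The support $\sigma(m)$ of this measure is the set of singularities of $\Pi_\pm$. For the pair of $H$ it equals $\sigma(H)$.

We denote the measures of $m_\pm$ by $\rho_\pm$, normalized so that their densities are $\im(m_\pm)/\pi$, and set $\rho=\rho_++\rho_-$. Boundary values from $\C^+$ define, almost everywhere on $\R$, the xi function and the {\em reflection coefficient}
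\begin{align}
\xi=\frac{\arg G}{\pi},\qquad R=\frac{m_++\overline{m_-}}{|m_++m_-|}.
\end{align}
They satisfy
\begin{align}\label{eqnR}
\re R=\cos\pi\xi,\quad 2\im m_\pm=|G|(\sin\pi\xi\pm\im R),\quad 1-|R|^2=4\det\im M.
\end{align}
In particular, $2\pi\sqrt{\det dF}=\sqrt{1-|R|^2}\,dx$. Any decoration of a pair is passed on to all of these quantities.

Two pairs {\em agree} on an open set $O\subseteq\R$ if $\tilde w_\pm=\alpha w_\pm+\beta$, where $\alpha$, $\beta$ are analytic across $O$ and $\alpha>0$ there. Equivalently, $\tilde\xi=\xi$ on $O$, so that $\alpha=\tilde G/G$ is analytic and positive on $O$, and $\tilde\rho_\pm=\alpha\rho_\pm$ on $O$. For the absolutely continuous parts, this just says that $\tilde R=R$ on $O$.

A real matrix function $S$ acts on pairs by $\tilde m=Sm$, where
\begin{align}
\tilde w_\pm=\frac{S_{21}+S_{22}w_\pm}{S_{11}+S_{12}w_\pm}.
\end{align}
We call $S$ {\em affine} if $S_{12}=0$. At real points where $\det S>0$ one has
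\begin{align}\label{eqnRot}
\tilde R=R\exp\left(\I\arg\frac{S_{11}+S_{12}w_-}{S_{11}+S_{12}w_+}\right).
\end{align}

Let $\zeta_1\neq\zeta_2$ be two {\em nodes} outside of $\sigma(m)$, with signs $\varsigma_1$, $\varsigma_2$ such that the ranges of $\Pi_{\varsigma_j}(\zeta_j)$ are different. If $N$ has these ranges as eigenspaces for the eigenvalues $\zeta_j$, then we call $z-N$ an {\em elementary matrix} at $m$. Three kinds will occur:
\begin{itemize}
\item[(a)] the nodes are $\zeta\in\C^+$ and $\bar\zeta$, and the signs are equal;
\item[(b)] the nodes lie in the same spectral gap, and the signs are opposite;
\item[(c)] in case~(S), both nodes lie below the spectrum.
\end{itemize}
For kind~(a), put $v=w_\pm(\zeta)$ and $t=\im\zeta/\im v$. Then $z-N$ is a scalar multiple of
\begin{align}\label{eqnB}
B_{\zeta,\pm}(z)=I+\frac{t}{z-\re\zeta}\begin{pmatrix}\re v&-1\\|v|^2&-\re v\end{pmatrix},
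\end{align}
and it acts as a step of the Schur algorithm,
\begin{align}\label{eqnSchur}
\frac{\tilde w-v}{\tilde w-\bar v}=\frac{z-\bar\zeta}{z-\zeta}\,\frac{w-v}{w-\bar v}.
\end{align}

A Darboux transformation in case~(D) acts by a matrix of kind~(a). Multiplying two matrices \eqref{eqnAdd}, one sees that two additions at different energies act by a matrix of kind~(c), followed by adding one real constant to both of $w_\pm$. Such a constant affects neither $\sigma(m)$ nor $R$, and it commutes with all further steps, so we omit it. In a product of elementary matrices, each factor is understood to be formed at the pair produced by its predecessors. A {\em chain} is such a product with factors of kind~(a) in case~(D), and of kind~(c) in case~(S).

If $P$ is any product of elementary matrices at $m$, and $f_\pm$ is the monic polynomial whose zeros are the nodes with sign $\pm$, then
\begin{align}\label{eqnFact}
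P=\hat P\,(f_+\Pi_++f_-\Pi_-),\qquad \det\hat P=1,
\end{align}
where $\hat P$ is analytic off $\sigma(m)$. For one factor this holds by definition. It follows in general since the projections of $Pm$ are $P\Pi_\pm P^{-1}=\hat P\Pi_\pm\hat P^{-1}$. The last identity and \eqref{eqnRot} show that chains preserve $\sigma(m)$ and $|R|$. Single additions preserve them as well.

From now on we fix an operator $H_0$ with pair $m^0$, and put $\Sigma=\sigma(H_0)$. A pair is {\em admissible} if
\begin{align}
\sigma(m)\subseteq\Sigma\qquad\text{and}\qquad |R|\le|R^0|\quad\text{almost everywhere}.
\end{align}
A {\em gap} is a bounded component $(a,b)$ of $\R\backslash\Sigma$. For an admissible pair, $G$ is meromorphic and has no zeros on a gap. Hence $R=\sgn(\mu-x)$ there for some $\mu\in[a,b]$. If $a<\mu<b$, then $\mu$ is a pole of exactly one of $m_\pm$, since $w_+w_-/G$ is analytic.

\begin{lemma}\label{lemLimit}
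Suppose that the pairs $m^n$ converge to a pair $m$.
\begin{itemize}
\item[(i)] If all $m^n$ are admissible, then so is $m$.
\item[(ii)] If $R^n$ converges almost everywhere on an open interval, then its limit there is $R$.
\item[(iii)] If $m^n$ agrees with $\tilde m^n$ on an open interval and $\tilde m^n$ converges to a pair $\tilde m$, then $m$ agrees with $\tilde m$ there.
\end{itemize}
\end{lemma}

\begin{proof}
All measures involved converge vaguely, and $\xi^n\to\xi$ in the weak$^\ast$ sense. In particular, $\sigma(m)\subseteq\Sigma$ in~(i). Since $\sqrt{\det}$ is concave and increasing on nonnegative two by two matrices, $2\sqrt{\det\im M^n(z)}$ dominates the Poisson integral of $\sqrt{1-|R^0|^2}$. Letting $n\to\infty$ and taking boundary values gives~(i).

In~(ii), $\xi^n\to\xi$ almost everywhere on the interval. By the exponential Herglotz representation, $\log G^n\to\log G$ locally in $L^2$ there, and hence almost everywhere along a subsequence. By \eqref{eqnR}, the functions $\im m^n_\pm$ then converge to limits whose sum is $\im G$. By Fatou's lemma these limits are at most $\im m_\pm$, so they equal $\im m_\pm$.

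In~(iii), the functions $\log(\tilde G^n/G^n)$ are analytic across the interval and have bounded imaginary parts. Thus they converge locally uniformly there too, and we may pass to the limit in the relation between the measures.
\end{proof}

\section{Approximation of Darboux matrices}\label{s3}

In this section and the next, $K$ is fixed and so large that $\Lambda=(-K,K)$ contains two points of $\Sigma$, and also $\inf\Sigma$ in case~(S). All nodes are required to lie in the disc $|z|<K$. We set $K'=K+1/K$ and write $\|\cdot\|$, $\|\cdot\|'$ for the supremum norms on
\[
D=\{|z|\ge K\}\cup\{\infty\},\qquad D'=\{|z|\ge K'\}\cup\{\infty\}.
\]
Whenever these norms are used, matrices are normalized to have determinant one. A product of elementary matrices is then analytic on $D$ and equals $I$ at infinity. Let $\cO$ be the set of all pairs $Tm^0$, where $T$ is a chain at $m^0$.

We first compare two products $P$, $P'$ of elementary matrices at an admissible pair $m$. Suppose that $h=f'_+f_-/(f_+f'_-)$ equals one at infinity. Let $\Omega$ be a smoothly bounded open set which contains all nodes and whose closure lies in $\{|z|<K\}\backslash\Sigma$. By \eqref{eqnFact},
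\[
X=\frac{f_-}{f'_-}P'P^{-1}=\hat P'\hat P^{-1}\bigl(I+(h-1)\tilde\Pi_+\bigr),\qquad \tilde\Pi_+=\hat P\Pi_+\hat P^{-1}.
\]
Here $X$ is analytic outside of $\Omega$ with $X(\infty)=I$, and $\hat P'\hat P^{-1}$ is analytic in $\overline\Omega$. Cauchy's formula therefore gives
\begin{align}\label{eqnRH}
X(z)=I+\frac1{2\pi\I}\int_{\partial\Omega}\frac{(1-h(u)^{-1})X(u)\tilde\Pi_+(u)}{z-u}\,du,\qquad z\notin\overline\Omega.
\end{align}
Since the Cauchy integral is bounded on $L^2(\partial\Omega)$, we conclude for fixed $P$ and $\Omega$ that $X\to I$ locally uniformly outside of $\overline\Omega$ whenever $h\to1$ uniformly on $\partial\Omega$.

\begin{lemma}\label{lemRunge}
Every elementary matrix $P$ of kind \emph{(a)} or \emph{(b)} at a pair $m\in\cO$ is a uniform limit on $D$ of chains at $m$.
\end{lemma}

\begin{proof}
In case~(D) only kind~(b) needs a proof. We may thus choose $\Omega$ connected and symmetric about $\R$. We let it contain the segment between the nodes for kind~(b), and an interval $\Omega_0$ below $\Sigma$ in case~(S). Put $F=f_+/f_-$. For kind~(a), divide $F$ by $((z-E)(z-E'))^{\pm1}$ with distinct $E$, $E'\in\Omega_0$, so that $F(\infty)=1$. This factor is supplied by one matrix of kind~(c).

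The components of the complement of $\Omega$ are simply connected, and $F$ is positive at their real points. Hence $F$ has a symmetric analytic logarithm on this complement which vanishes at infinity. By Runge's theorem, this logarithm is a uniform limit of symmetric sums $\sum c_j/(z-\zeta_j)$. As $\Omega$ is connected, we can take $\zeta_j\in\Omega_0$ in case~(S) and $\zeta_j\in\Omega\backslash\R$ in case~(D). Moreover,
\[
\left(\frac{z-\zeta_j+c_j/n}{z-\zeta_j}\right)^n\to\exp\frac{c_j}{z-\zeta_j},\qquad n\to\infty.
\]
So there are chains $P'$ with $h\to1$ uniformly on $\partial\Omega$, and \eqref{eqnRH} applies.
\end{proof}

Along a sequence of chains, the spectral data at high energies may get out of control. We now introduce a quantity which measures this. Fix $K<K_1<K_2<K'$ and define for $|z|>K_j$
\[
\cP_jf(z)=\frac1{2\pi\I}\int_{|u|=K_j}\left(\frac{1-K_j^2/u^2}{1-K_j^2/z^2}\right)^2\frac{zf(u)}{u(z-u)}\,du.
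\]
This makes sense whenever $f(u)=O(|\im u|^{-2})$, and $\cP_jf=f$ if $f$ is analytic for $|u|\ge K_j$, including infinity. For a pair $m$, let $U_m$ be the affine matrix on $D'$ which acts by $w\mapsto\alpha_m(w+\beta_m)$, where
\[
\alpha_m=\exp\cP_1(\log G-\log G^0),\qquad \beta_m=\cP_2(w_+/\alpha_m-w^0_+).
\]
On the two circles we have the standard bounds
\begin{align}\label{eqnHerg}
|w_\pm(u)|\le C|\im u|^{-1},\qquad |\log G(u)|\le C\bigl(1+\bigl|\log|\im u|\bigr|\bigr),
\end{align}
where $C$ only depends on bounds for $w_\pm$ and $\log G$ at one point. Hence $U_m$ depends continuously on $m$. The reproducing property shows that
\begin{align}\label{eqnCov}
U_{Sm}=SU_m
\end{align}
if $S$ is affine and analytic on $D$, and $Sm$ is a pair. Now set
\begin{align}\label{eqnKappa}
\kappa(m)=\inf\,\liminf_{n\to\infty}\log\bigl(1+\|U_{m^n}^{-1}T_n-I\|'\bigr)\in[0,\infty],
\end{align}
where the infimum runs over all sequences of chains $T_n$ at $m^0$ with $m^n=T_nm^0\to m$. By diagonal arguments, $\kappa$ is lower semicontinuous and a finite infimum is realized by some sequence. Clearly $\kappa(m^0)=0$.

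If $\kappa(m)<\infty$, we say that $S$ is {\em available} at $m$ if for some sequence $m^n$ realizing $\kappa(m)$ there are chains $S_n$ at $m^n$ with $\|S_n-S\|\to0$.

\begin{lemma}\label{lemKappa}
The function $\kappa$ has the following properties.
\begin{itemize}
\item[(i)] For finite $c$, the set $\{\kappa\le c\}$ is compact and consists of admissible pairs.
\item[(ii)] If $\kappa(m)=0$, then $U_m$ is a uniform limit on $D'$ of chains at $m^0$, and $m=U_mm^0$. In particular, $m$ agrees with $m^0$ for $|x|>K'$.
\item[(iii)] If $S$ is available at $m$, then $Sm$ is a pair with $\kappa(Sm)<\infty$. If $S$ is also affine, then $\kappa(Sm)\le\kappa(m)$. Moreover, there are $C$, $\eta>0$, depending only on $m$, such that
\[
\kappa(Sm)\le\kappa(m)+C\|S_{12}\|\qquad\text{whenever }\|S-I\|\le\eta.
\]
\end{itemize}
\end{lemma}

\begin{proof}
If chains $T_n$ are bounded on $D'$, then a subsequence of $T_nm^0$ converges to $Tm^0$, where $T$ is analytic near infinity. This limit is a pair. Otherwise one of its functions would be a real or infinite constant, so $m^0_+$ or $m^0_-$ would be meromorphic at infinity. This contradicts the asymptotics $m^0_\pm\sim\I$ in case~(D) and $m^0_\pm\sim\I\sqrt z$ in case~(S), as $z\to\I\infty$.

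Now suppose that $U_{m^n}^{-1}T_n$ is bounded on $D'$. Write $m^n=A_n\check m^n$ with constant affine $A_n$, where $|\check G^n(\I)|=1$ and $\re\check m^n_+(\I)=0$. Then $U_{\check m^n}$ is bounded by \eqref{eqnHerg}, and $U_{m^n}=A_nU_{\check m^n}$. Evaluation at infinity shows that $A_n$ is bounded, and hence so is $T_n$. Together with Lemma~\ref{lemLimit} this proves~(i), and~(ii) is immediate.

The first paragraph also shows that $Sm$ is a pair in~(iii). Since $1+\|\cdot-I\|'$ is submultiplicative,
\[
\kappa(Sm)\le\kappa(m)+\|U_{Sm}^{-1}SU_m-I\|'.
\]
For affine $S$ the last term vanishes by \eqref{eqnCov}. For $S$ close to $I$, write $S=AL$, where $Aw=\alpha w+\beta$ is affine and $Lw=w/(1+\gamma w)$ with $\gamma=S_{12}/S_{11}$. The bounds \eqref{eqnHerg} hold uniformly for $\tilde m=Sm$. With $y=|\im u|$, we obtain on the two circles
\[
Lw_+-w_+=-\gamma w_+\,A^{-1}\tilde w_+=O(\|\gamma\|y^{-2}),
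\]
as well as
\[
\log\tilde G-\log\alpha-\log G=O(\|\gamma\|y^{-2}).
\]
Indeed, the last expression equals $-\log(1+\gamma w_+)-\log(1+\gamma w_-)$ for $y\ge2C\|\gamma\|$, and for smaller $y$ it suffices to use \eqref{eqnHerg}. Inserting this into the definition of $U_{Sm}$ gives $A^{-1}U_{Sm}=U_m+O(\|\gamma\|)$ on $D'$, and thus $U_{Sm}^{-1}SU_m=I+O(\|\gamma\|)$.
\end{proof}

Uniform limits of available matrices are available. Furthermore, if $S$ is available at $m$ and $P$ is an elementary matrix of kind~(a) or~(b) at $Sm$, then $PS$ is available at $m$. This is because the elementary matrices with the same nodes at $S_nm^n$ converge to $P$, and Lemma~\ref{lemRunge} applies to them.

\section{Prescribing spectral data on a bounded interval}\label{s4}

Let $\kappa(m)<\infty$. We begin with two affine deformations of $m$, which do not increase $\kappa$. For isolated Dirichlet eigenvalues, both go back to \cite{gst}.

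First, suppose that $\rho_\pm$ has an atom of mass $\omega$ at $\mu\in\Lambda$. Then by \eqref{eqnB}, the matrices $B_{\mu+\I y,\pm}$ tend, as $y\downarrow0$, to the matrix acting by $w\mapsto w\pm\omega/(z-\mu)$. It moves this atom to $\rho_\mp$ and changes nothing else. Thus any atom of $\rho$ in $\Lambda$ can be assigned entirely to either side.

Second, suppose that a gap whose closure lies in $\Lambda$ contains a pole $\mu$ of $m_\pm$, and let $\tilde\mu$ be another point of this gap. The matrix of kind~(b) with sign $\pm$ at $\mu$ and sign $\mp$ at $\tilde\mu$ is affine, and it multiplies $G$ by $(z-\mu)/(z-\tilde\mu)$. Thus it moves the pole to $\tilde\mu$, and it leaves $R$ unchanged outside of the gap.

The next two lemmas change $R$ on $\Sigma$. The first one acts where there is absolutely continuous spectrum, and the second one where there is none.

\begin{lemma}\label{lemRot}
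Let $\kappa(m)<\infty$ and $\delta>0$, and let $\theta$ be a bounded real function on $\Lambda$ which vanishes wherever $\im G=0$. For all small $\eps>0$ there is a pair $\tilde m$ with
\[
|\tilde R|=|R|,\qquad \kappa(\tilde m)\le\kappa(m)+\delta\eps,\qquad \int_\Lambda|\tilde R-R\,\E^{-\I\eps\theta}|\,dx\le\delta\eps.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eqnRH} with $P=I$ and with $\Omega$ consisting of two small discs. It shows that, up to a scalar factor and away from these discs,
\[
B_{\zeta+\eps c,+}B_{\zeta,-}=I-\eps\left(\frac{c\,\Pi_+(\zeta)}{z-\zeta}+\frac{\bar c\,\Pi_+(\bar\zeta)}{z-\bar\zeta}\right)+O(\eps^2),\qquad c\in\C.
\]
The upper right entry of $\Pi_+$ is $1/G\neq0$. So let $\gamma$ be any real rational function which vanishes at infinity and has only simple nonreal poles, all in $|z|<K$. Taking products, we get available matrices $S$ with
\begin{align}\label{eqnFlow}
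S=I+O(\eps),\qquad \gamma_\eps=S_{12}/S_{11}=\eps\gamma+O(\eps^2),
\end{align}
uniformly on $\R\cup D$. By \eqref{eqnRot}, the pair $\tilde m=Sm$ has $\tilde R=R\,\E^{\I\omega_\eps}$, where $\omega_\eps=\arg(1+\gamma_\eps w_-)-\arg(1+\gamma_\eps w_+)$. Clearly $\omega_\eps/\eps\to-\gamma\im G$ almost everywhere. We claim that
\begin{align}\label{eqnDefect}
\limsup_{\eps\to0}\int_\Lambda\left|\frac{\omega_\eps}\eps+\gamma\im G\right|dx\le2\pi\int_{\overline\Lambda}|\gamma|\,d\rho_{\rm s},
\end{align}
where $\rho_{\rm s}$ is the singular part of $\rho$.

On a compact interval $\Delta$ where $|\gamma|<t$, and for small $\eps$, the function $|\omega_\eps|/\eps$ is bounded by the sum $g_\eps$ of the four functions $\eps^{-1}|\arg(1\pm\eps tm_+)|$, $\eps^{-1}|\arg(1\pm\eps tm_-)|$. We have $g_\eps\to2t\im G$ almost everywhere. On the other hand, $g_\eps\,dx\to2\pi t\,d\rho$ vaguely, because for real $c\to0$ the Herglotz--Nevanlinna functions $c^{-1}\log(1+cm_\pm)$ have absolutely continuous measures and tend to $m_\pm$. By Fatou's lemma, the contribution of $\Delta$ to the left-hand side of \eqref{eqnDefect} is therefore at most $2\pi t\rho_{\rm s}(\Delta)$. Summing over fine partitions proves the claim.

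Now regard $\theta/\im G$ as an element of $L^1(\Lambda;\rho)$ which vanishes on a carrier of $\rho_{\rm s}$, and approximate it by a continuous function with compact support in $\Lambda$. Extended by zero, the latter is a uniform limit on $\R\cup D$ of functions $\gamma$ as above, namely Riemann sums of its Poisson integral. Hence we can make
\[
\int_\Lambda|\gamma\im G-\theta|\,dx+\int_{\overline\Lambda}|\gamma|\,d\rho_{\rm s}+\|\gamma\|
\]
arbitrarily small. The assertion follows from \eqref{eqnDefect} and Lemma~\ref{lemKappa}~(iii).
\end{proof}

\begin{lemma}\label{lemJump}
Let $\kappa(m)<\infty$ and $\lambda\in\Sigma\cap\Lambda$. Suppose that the limits $a_\pm=w_\pm(\lambda+\I0)$ exist, are real, and that $g=a_+-a_-\ne0$. Then there are $t>0$ and, along a sequence $\tau\downarrow0$, pairs $\tilde m$ with
\[
|\tilde R|=|R|,\qquad\kappa(\tilde m)\le\kappa(m)+O(\tau^2),\qquad\int_\Lambda|\tilde R-(1-2\chi_\tau)R|\,dx=o(\tau),
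\]
where $\chi_\tau$ is the characteristic function of the interval between $\lambda-2tg\tau$ and $\lambda$.
\end{lemma}

\begin{proof}
We use the variable $Z=(z-\lambda)/\tau$, in which $w_\pm\to a_\pm$ locally uniformly on $\C^+$ as $\tau\to0$. Let $m^n\in\cO$ realize $\kappa(m)$. In the next paragraph, $\tau$ is small and $n$ is large depending on $\tau$.

Put $\nu_\pm(Z)=\im Z\,(1+|w^n_\pm(Z)|^2)/|\im w^n_\pm(Z)|$. For $|Z|<1$, Pick's inequality gives
\[
\bigl|w^n_\pm(\I)-\overline{w^n_\pm(Z)}\bigr|^2\le4\,|\im w^n_\pm(\I)|\,\frac{1+|w^n_\pm(Z)|^2}{\nu_\pm(Z)}.
\]
Hence $w^n_\pm(Z)=a_\pm+o(1)$ uniformly at all such points with $\nu_\pm(Z)\ge1$. Let $r\to0$ so slowly with $\tau$ that $\nu_\pm(\I r/2)>1$. If both $\nu_+$ and $\nu_-$ were at least one on the half-disc $|Z|<r$, then $w^n_\pm$ would extend analytically across $(-r,r)$ with $G^n\neq0$. This is impossible because $\lambda\in\Sigma=\sigma(m^n)$. So one of $\nu_\pm$ equals one at some point $Z_0$ of the half-disc. Passing to subsequences and using the symmetry between the two sides, we may assume that it is always $\nu_+$.

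As $n\to\infty$, a subsequence of the matrices $B_{Z_0,+}$ at $m^n$ converges to a rational matrix $B$, which is available at $m$ by Lemma~\ref{lemRunge}. As $\tau\to0$, we have
\[
B\to I+\frac tZ\begin{pmatrix}a_+&-1\\a_+^2&-a_+\end{pmatrix},\qquad t=\frac1{1+a_+^2},
\]
and this limit maps the constants $a_+$, $a_-$ to $a_+$ and $a_-+tg^2/(Z+tg)$.

Next apply $B_{Z_1,-}$ with $Z_1=-tg+\I y$ to the pair $Bm$. The parameter of this matrix in \eqref{eqnB} tends to $-y^2/(tg^2)$. By the intermediate value theorem, we can choose $y=t|g|+o(1)$ such that the coefficient of $1/Z$ in the upper right entry of $S=B_{Z_1,-}B$ vanishes. Then $S$ is available at $m$, and uniformly in $\tau$,
\begin{align}\label{eqnTail}
S=I+O(Z^{-1}),\qquad S_{12}=O(Z^{-2}),\qquad |Z|\to\infty.
\end{align}
For $\tilde m=Sm$, Lemma~\ref{lemKappa}~(iii) gives the bound on $\kappa$. A direct computation shows that the limit of $S$ maps $a_+$, $a_-$ to $a_+-2tg^2/(Z+2tg)$ and $a_-$. The difference of these two functions is $gZ/(Z+2tg)$.

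It remains to control boundary values. In the variable $Z$, the Herglotz representation reads
\[
m_\pm(Z)=\re m_\pm(\I)+Z\im m_\pm(\I)+(1+Z^2)\int_\R\frac{d\pi_\pm(x)}{x-Z},
\]
with measures $\pi_\pm$ of mass at most $\im m_\pm(\I)\to0$. Using the weak type estimate for Cauchy transforms, we infer for every $c>0$ that
\begin{align}\label{eqnWeak}
\bigl|\{Z\in\R:|w_\pm-a_\pm|>c(1+Z^2)\}\bigr|\to0,\qquad\int_\R\frac{\im G}{1+Z^2}\,dZ\to0.
\end{align}
On bounded sets it follows that $R\to\sgn g$ and $\tilde R\to\sgn(gZ/(Z+2tg))$ in measure. For large $|Z|$, \eqref{eqnRot} and \eqref{eqnTail} show that $|\tilde R-R|\le CZ^{-2}\im G$ outside of the sets in \eqref{eqnWeak}, provided that $c$ is small. Thus the integral in the assertion, taken with respect to $dZ$, tends to zero.
\end{proof}

Let $\Lambda_\circ$ be the open interval between the infimum and the supremum of $\Sigma\cap\Lambda$. Both endpoints of any gap in $\Lambda_\circ$ lie in $\Lambda$. We now combine the four deformations.

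\begin{proposition}\label{propPhase}
Let $\kappa(m)=0$, and let $R'$ be a measurable function on $\Lambda_\circ$ with $|R'|=|R|$. Suppose that $R'$ is real wherever $|R'|=1$, and that on each gap $(a,b)\subseteq\Lambda_\circ$ it equals $\sgn(\mu'-x)$ for some $\mu'\in[a,b]$. Then there is a pair with $\kappa=0$ whose reflection coefficient equals $R'$ on $\Lambda_\circ$.
\end{proposition}

\begin{proof}
Consider the complete metric space of all $F\in L^1(\Lambda_\circ)$ with $|F|=|R'|$. Let $k(F)$ be the infimum of $\kappa$ over all pairs whose reflection coefficient is $F$ on $\Lambda_\circ$. By Lemma~\ref{lemKappa}~(i) and Lemma~\ref{lemLimit}~(ii), $k$ is lower semicontinuous and a finite infimum is attained. Let $\mathcal A(F)$ be the integral over $\Lambda_\circ$ of the distance from $F(x)$ to $R'(x)$ along the circle of radius $|R'(x)|$. This functional is Lipschitz continuous.

Fix $L>0$ and put $\Phi=\mathcal A+Lk$. Ekeland's principle \cite{ek} provides a point $R^\ast$ with $\Phi(R^\ast)\le\Phi(R)=\mathcal A(R)$ and
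\begin{align}\label{eqnEk}
\Phi(F)\ge\Phi(R^\ast)-\tfrac12\|F-R^\ast\|_{L^1}\qquad\text{for all }F.
\end{align}
We will show that $R^\ast=R'$. Then $k(R')\le\mathcal A(R)/L$ for every $L$, which is the assertion. Let $m^\ast$ attain $k(R^\ast)$. If $R^\ast\neq R'$, then one of three cases occurs.

In the first case, $R^\ast\ne R'$ on a set of positive measure on which $\im G^\ast>0$. On a subset where their distance is bounded from below, choose $\theta=\pm1$ such that $R^\ast\E^{-\I\eps\theta}$ moves towards $R'$ along a shortest arc, and put $\theta=0$ elsewhere. This rotation lowers $\mathcal A$ by $\eps\int|\theta R^\ast|\,dx$, and it moves $R^\ast$ by at most the same amount in $L^1$. Lemma~\ref{lemRot} with small $\delta$ contradicts \eqref{eqnEk}.

In the second case, $R^\ast\neq R'$ on a subset of $\Sigma$ of positive measure on which $\im G^\ast=0$. There $R^\ast=-R'\in\{\pm1\}$. Almost every point of this set is a density point at which Lemma~\ref{lemJump} applies. That lemma lowers $\Phi$ by at least $2\pi t|g|\tau+o(\tau)$ and moves $R^\ast$ by $4t|g|\tau+o(\tau)$. This again contradicts \eqref{eqnEk}.

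In the third case, $R^\ast=\sgn(\mu-x)$ on some gap $(a,b)$ with $\mu\neq\mu'$. If $a<\mu<b$, we move the pole a distance $d$ towards $\mu'$. This lowers $\Phi$ by at least $\pi d$ and moves $R^\ast$ by $2d$, contradicting \eqref{eqnEk}. If $\mu$ is an endpoint, say $\mu=b$, we get the same contradiction once we have created a pole near $b$ inside the gap, with arbitrarily small change of $R^\ast$ and increase of $\kappa$. Here $G^\ast$ is positive and $m^\ast_\pm$ are increasing on the gap. If both have finite limits at $b$, then Lemma~\ref{lemJump} with $\lambda=b$ and $g>0$ creates such a pole. If $w^\ast_\pm\to\pm\infty$ at $b$ for one of the signs, then we use \eqref{eqnFlow} with $\pm\gamma(b)<0$. In this case $1+\gamma_\eps w^\ast_\pm$ has a zero in the gap, which is the required pole.
\end{proof}

So far $|R|$ has been kept fixed, and the singular parts of $\rho_\pm$ have been ignored. Both are now dealt with by passing to weak limits.

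\begin{proposition}\label{propLocal}
For every admissible pair $m^1$ there is a pair $m$ with $\kappa(m)=0$ which agrees with $m^1$ on $\Lambda_\circ$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemKappa}~(i) and Lemma~\ref{lemLimit}~(iii), it suffices to treat a dense set of admissible pairs. We first show that we may assume that
\begin{align}\label{eqnNice}
|R^1|<1\text{ almost everywhere on }\Sigma,\qquad\rho^1_{\rm s}(\Sigma)=0.
\end{align}
Let $G^\circ$ be a Herglotz--Nevanlinna function with argument $\pi/2$ on $\Sigma$ and $\pi\xi^1$ off $\Sigma$. Write $G^\circ=m^\circ_++m^\circ_-$ by giving each pole outside of $\Sigma$ to the side which has it in $m^1$, and halving the rest. Almost everywhere on $\Sigma$ we have $m^\circ_++\overline{m^\circ_-}=0$ and $\im m^\circ_\pm>0$. Off $\Sigma$, the functions $G^\circ$ and $G^1$ have the same sign. Therefore $m^1+\eps m^\circ$ is admissible and has the first property in \eqref{eqnNice}.

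Now apply a constant rotation matrix, which changes neither the spectrum nor $|R|$. The singular parts of the rotated measures are carried by the points where $m^1_\pm+\eps m^\circ_\pm$ has a real or infinite boundary value. These points form a null set in $\Sigma$. By spectral averaging \cite[Chapter~9]{cmr}, the rotated measures give no mass to a fixed null set for almost every angle. A small rotation thus yields \eqref{eqnNice}.

Next we construct a pair with $\kappa=0$ and $R=|R^1|$ on $\Sigma\cap\Lambda_\circ$. Define $\xi_0$, $\xi'$ by $\cos\pi\xi_0=|R^0|$ and $\cos\pi\xi'=|R^1|$, so that $\xi_0\le\xi'\le1-\xi_0$. There are finite unions of intervals $O_n$ such that the functions $\xi^n$, equal to $1-\xi_0$ on $O_n$ and to $\xi_0$ elsewhere, converge to $\xi'$ in the weak$^\ast$ sense on $\Sigma\cap\Lambda_\circ$. Adding finitely many gaps to $O_n$, we may assume that $\xi^n$ is constant on each gap. By Proposition~\ref{propPhase}, applied to $m^0$, there are pairs $m^n$ with $\kappa(m^n)=0$ and $R^n=\cos\pi\xi^n$ on $\Lambda_\circ$.

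Between consecutive endpoints of $O_n$ we have $\xi^n\le1/2$ throughout or $\xi^n\ge1/2$ throughout. Up to a factor which is analytic there, $G^n$ thus takes its values in a quadrant. Such a function belongs locally to the Hardy space $H^p$ for $p<2$. Hence on $\Lambda_\circ$ the singular part of $\rho^n$ consists of finitely many atoms. As $R^n$ is real, the absolutely continuous parts of $\rho^n_+$ and $\rho^n_-$ coincide there.

Pass to a subsequence along which $G^n$ converges to some $G$, with measure $\rho$. Given $\delta>0$, assign the atoms of mass greater than $\delta$ to $\rho^n_+$; their number is bounded. Assign the others, from left to right, so that their signed partial sums stay in $[-\delta,\delta]$. Let $n\to\infty$ and then $\delta\to0$ along subsequences. We get a pair with $\kappa=0$ and sum $G$, for which $|\rho_+-\rho_-|$ is dominated on $\Lambda_\circ$ by the pure point part of $\rho$. Its reflection coefficient is therefore real on $\Lambda_\circ$, and it equals $\cos\pi\xi'=|R^1|$ on $\Sigma\cap\Lambda_\circ$.

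By \eqref{eqnNice}, Proposition~\ref{propPhase} applies to this pair with $R'=R^1$. The resulting pair has $R=R^1$ on $\Lambda_\circ$. Again by \eqref{eqnNice}, it can fail to agree with $m^1$ on $\Lambda_\circ$ only in the sides to which the poles in the gaps are assigned. We reassign them one after another and pass to the limit.
\end{proof}

\section{Density results}\label{s5}

It remains to let $K\to\infty$ and to return to potentials. This will be done for Dirac operators, to which case~(S) is reduced by the Miura transformation.

A function $f$ which is analytic and polynomially bounded in a half-plane $\im z\ge Y>0$ has the form $f(z)=\int\hat f(\alpha)\E^{2\I z\alpha}d\alpha$, with a distribution $\hat f$ supported in $[0,\infty)$. Let $\|f\|_\ell\in[0,\infty]$ be the norm of $\hat f$ in $L^2(-\infty,\ell)$. By the Paley--Wiener theorem,
\begin{align}\label{eqnPW}
\|fg\|_\ell\le\E^{2Y\ell}\sup|f|\,\|g\|_\ell,\qquad\|f\|_\ell\le C_{Y,\ell}\sup|zf(z)|,
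\end{align}
with suprema over the half-plane. Suppose that $f$ is a difference of two Herglotz--Nevanlinna functions and that all $\|f\|_\ell$ are finite. Then, up to constants, these are the local $L^2$ norms of the Fourier transform of the difference of the two measures. The following lemma is known in substance from Krein's theory of accelerants (cf.\ \cite{den,gsa}). We include a proof along the lines of \cite{si}.

\begin{lemma}\label{lemKrein}
Let $m$ be the pair of an operator of type \emph{(D)}. Then $m_\pm\to\I$ uniformly as $\im z\to\infty$, and $\|m_\pm-\I\|_\ell<\infty$ for all $\ell$. If $m^n$ are pairs of such operators with $\|m^n_\pm-m_\pm\|_\ell\to0$ for all $\ell$, then $Q_n\to Q$ in $L^2_{\loc}$.
\end{lemma}

\begin{proof}
It suffices to consider the right half-line. Put $q=q_{\rm am}+\I q_{\rm sc}$ and $s(x)=(m_+-\I)/(m_++\I)$, where $m_+$ is taken at the base point $x$. By \eqref{eqnPW}, it is enough to prove the corresponding claims for $s(0)$. The Riccati equation $s'=\bar q-2\I zs-qs^2$ gives
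\[
s(x)=\E^{2\I z(\ell-x)}s(\ell)-\int_x^\ell\E^{2\I z(t-x)}\bigl(\bar q(t)-q(t)s(t)^2\bigr)dt.
\]
Since $|s|\le1$, we see that $s(0)\to0$ uniformly as $\im z\to\infty$. Regard this identity as a linear Volterra equation with coefficient $qs$. Iteration shows that $s(x)$ is the sum of a function in the Hardy space $H^2$ and of $\E^{2\I z(\ell-x)}$ times a bounded function, and that $\|s(x)\|_{\ell-x}$ is bounded for $0\le x\le\ell$.

Set $A(\,\cdot\,,x)=\widehat{s(x)}$. Comparing the identity at $x$ and at $0$, we get for $x<\alpha<\ell$
\begin{align*}
-\bar q(\alpha)&=A(\alpha,0)-\int_0^\alpha q(t)(A\ast A)(\alpha-t,t)\,dt,\\
A(\alpha-x,x)&=A(\alpha,0)-\int_0^xq(t)(A\ast A)(\alpha-t,t)\,dt.
\end{align*}
Let $d(x)=\|s_n(x)-s(x)\|_{\ell-x}$, which is continuous, and $\omega(x)=\int_0^x(|q_n-q|+|q|d)\,dt$. As long as $d\le1$, the two equations yield
\[
|q_n-q|(x)\le|A_n-A|(x,0)+C\omega(x),\qquad d(x)\le d(0)+C\omega(x),
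\]
where $C$ depends only on $q$ and $\ell$. Gronwall's lemma gives $\omega=O(d(0))$. So for small $d(0)$ the bound $d\le1$ persists on $[0,\ell]$, and $\|q_n-q\|_{L^2(0,\ell)}=O(d(0))$.
\end{proof}

By Lemma~\ref{lemKrein} and \eqref{eqnPW}, also $\|\log(G/2\I)\|_\ell<\infty$. Thus $\rho_\pm-dx/\pi$ and $\xi-1/2$ have locally square integrable Fourier transforms. Their convolutions with a band-limited Schwartz function lie in $L^2$ and tend to zero at infinity. By positivity, the masses $\rho_\pm([x,x+1])$ are bounded, and the translates of $\rho_\pm$ and $\xi$ by $x$ converge vaguely to $dx/\pi$ and $1/2$ as $|x|\to\infty$. In particular, $G(x+\I y)\to2\I$ for each $y>0$, and the lengths of spectral gaps tend to zero at infinity.

\begin{lemma}\label{lemHigh}
Let $m^0$, $m^1$ be the pairs of two operators of type \emph{(D)}, and let $k_j\to\infty$, $\delta_j\to0$. Suppose that the pair $m^{(j)}$ agrees with $m^1$ for $|x|<k_j-\delta_j$ and with $m^0$ for $|x|>k_j+\delta_j$, and that $m^{(j)}_\pm-m^0_\pm=O(1/z)$ in some upper half-plane. Then $\|m^{(j)}_\pm-m^1_\pm\|_\ell\to0$ for every $\ell$.
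\end{lemma}

\begin{proof}
These norms are finite, so we have to show that $(\rho^{(j)}_\pm-\rho^1_\pm)\ast\varphi\to0$ in $L^2$ for every band-limited Schwartz function $\varphi$. Take another such function $\phi$ whose Fourier transform is one on a large interval, containing zero and the support of that of $\varphi$ in its interior. If $\nu$ is one of $\rho^0_\pm-\rho^1_\pm$ or $\xi^0-\xi^1$, then
\begin{align}\label{eqnSplit}
\nu=\nu\ast\phi+\vartheta',\qquad \vartheta=\nu\ast\Bigl(1_{(0,\infty)}-\int_{-\infty}^{\,\cdot}\phi\Bigr).
\end{align}
By the preceding remarks, $\nu\ast\phi\in L^2$, the function $\vartheta$ is bounded and tends to zero at infinity, and $\vartheta\ast\varphi=0$.

Let $\chi_j$ be the characteristic function of $\{|x|>k_j\}$. Then $(\chi_j\nu)\ast\varphi\to0$ in $L^2$. This is clear for the first term in \eqref{eqnSplit}. For the second one, an integration by parts leaves boundary terms which tend to zero and
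\[
(\chi_j\vartheta)\ast\varphi'=((\chi_j-1)\vartheta)\ast\varphi'.
\]
These two expressions show that this function decays rapidly away from $\pm k_j$, uniformly in $j$, and it tends to zero at bounded distance from these points. Hence it suffices to prove that
\begin{align}\label{eqnGoal}
\sum_{n\in\Z}|\nu_j|([n,n+1])^2\to0,\qquad \nu_j=\rho^{(j)}_\pm-(1-\chi_j)\rho^1_\pm-\chi_j\rho^0_\pm.
\end{align}

For $i=0,1$ we have, with an improper integral,
\[
u^i_j(z)=\log\frac{G^{(j)}(z)}{G^i(z)}=\int_\R\frac{\xi^{(j)}(x)-\xi^i(x)}{x-z}\,dx,
\]
since both sides have the same imaginary part and vanish at $\I\infty$. Apart from a bounded function supported within $\delta_j$ of $\pm k_j$, the numerator is $\chi_j(\xi^0-\xi^1)$ for $i=1$ and $(\chi_j-1)(\xi^0-\xi^1)$ for $i=0$.

Fix $0<\eps<1$ and remove the discs of radius $\eps$ around $\pm k_j$ from the strip $|\im z|\le1$. We consider $u^1_j$ on the remaining part with $|\re z|\le k_j$, and $u^0_j$ on the part with $|\re z|\ge k_j$. Let $[u]$ denote the $\ell^2$ norm of the sequence of suprema of $|u|$ over $n\le\re z\le n+1$. Now insert \eqref{eqnSplit} for $\nu=\xi^0-\xi^1$. Hilbert's inequality for the first term and an integration by parts for the second one show that the points $|x|>X$ contribute at most
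\[
C_\eps\Bigl(\|\nu\ast\phi\|_{L^2(|x|>X)}+\sup_{|x|\ge X}|\vartheta|+\delta_j\Bigr)
\]
to $[u^i_j]$ for large $j$. The points $|x|\le X$ contribute nothing to $u^1_j$, and $O(1/z)$ to $u^0_j$. Consequently $[u^i_j]\to0$.

We have $\nu_j=(\exp u^1_j-1)\rho^1_\pm$ for $|x|<k_j-\eps$, and $\nu_j=(\exp u^0_j-1)\rho^0_\pm$ for $|x|>k_j+\eps$. These parts thus satisfy \eqref{eqnGoal}. Finally, $G^{(j)}(\pm k_j+\I\eps)\to2\I$. Hence for large $j$, all measures involved give mass at most $5\eps$ to each of the two remaining intervals. As $\eps$ is arbitrary, \eqref{eqnGoal} follows.
\end{proof}

We are now ready for the main result. In its statement, $R^0$ and $R^1$ are the reflection coefficients of $H_0$ and $H_1$.

\begin{theorem}\label{thmMain}
Let $H_0$ and $H_1$ be operators of the same type satisfying Hypothesis~\ref{hyp}. Then the following are equivalent.
\begin{itemize}
\item[(i)] The potential of $H_1$ is a limit of potentials, each obtained from that of $H_0$ by finitely many Darboux transformations. The limit is taken in $L^2_{\loc}$ in case \emph{(D)} and in $H^{-1}_{\loc}$ in case \emph{(S)}.
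\item[(ii)] $\sigma(H_1)\subseteq\sigma(H_0)$ and $|R^1|\le|R^0|$ almost everywhere.
\end{itemize}
\end{theorem}

\begin{proof}
Convergence of potentials implies convergence of transfer matrices. In case~(S), one uses the quasi-derivatives $f'-W_nf$ for this, where $W_n$ are primitives of $V_n$ which converge in $L^2_{\loc}$. Since $H_1$ is in the limit point case, the Weyl functions converge too, in case~(S) after adding the same real constant to both of $w^n_\pm$. Thus (i) implies (ii) by Lemma~\ref{lemLimit}~(i).

Conversely, let $m^1$ be admissible. For large $K$, let $m^K$ be the pair from Proposition~\ref{propLocal}. It agrees with $m^1$ on $\Lambda_\circ$ and with $m^0$ for $|x|>K'$. By Lemma~\ref{lemKappa}~(ii), we have $m^K=Um^0$ and there are chains $T_n\to U$ on $D'$. All these matrices equal $I$ at infinity, so
\begin{align}\label{eqnInf}
U=I+O(1/z),\qquad \|z(T_n-U)\|'\to0.
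\end{align}

In case~(D), $m^0_\pm$ is bounded in some upper half-plane. By \eqref{eqnInf}, in a smaller one we have $m^K_\pm-m^0_\pm=O(1/z)$, and $z(T_nm^0-m^K)_\pm\to0$ uniformly. Hence $\|(T_nm^0-m^K)_\pm\|_\ell\to0$ by \eqref{eqnPW}. Since the gaps of $H_0$ become short, the endpoints of $\Lambda_\circ$ are $\pm K+o(1)$. So Lemma~\ref{lemHigh} gives $\|m^K_\pm-m^1_\pm\|_\ell\to0$ as $K\to\infty$. A diagonal sequence and Lemma~\ref{lemKrein} yield~(i).

In case~(S), fix $E<\inf\Sigma$. For an operator with spectrum in $\Sigma$, normalize $\psi_\pm(E,0)=1$ and let $p$ be the logarithmic derivative of $\psi_+(E,\cdot\,)+\psi_-(E,\cdot\,)$. Then $V=E+p'+p^2$. The Dirac operator with $q_{\rm sc}=0$ and $q_{\rm am}=-p$ has the Weyl functions
\begin{align}\label{eqnMiura}
\pm\frac{w_\pm(E+k^2)-c}{k},\quad k\in\C^+,\qquad c=\frac{w_+(E)+w_-(E)}2,
\end{align}
because the first component of a solution of the Dirac equation solves the Schr\"odinger equation, and the second one equals $(f_1'-pf_1)/k$. Note that \eqref{eqnMiura} does not change when a constant is added to $w_\pm$. We apply the same formula to $m^K$.

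For $m^1$ and all pairs in $\cO$, and hence for $m^K$, the function $G$ is analytic and negative below $\inf\Sigma$. Being increasing there, it has no atom at $\inf\Sigma$. Thus $m^K$ agrees with $m^1$ on all of $(-\infty,\sup\Lambda_\circ)$. Agreement is preserved by \eqref{eqnMiura}, at $k=0$ because of the choice of $c$. In the variable $k$, the interval from $\sup\Lambda_\circ$ to $K'$ has length $o(1)$. Moreover, $w^0_\pm(E+k^2)=O(k)$ in an upper half-plane. So \eqref{eqnInf} shows that, in a smaller one, $w^K_\pm-w^0_\pm$ is bounded and $T_nw^0_\pm-w^K_\pm\to0$ uniformly. The constants $c$ converge as well. After the division by $k$ in \eqref{eqnMiura}, we are exactly in the situation of case~(D). We obtain Darboux transforms $V_n$ of $V_0$ with $p_n\to p$ in $L^2_{\loc}$, where $p$ belongs to $H_1$. Hence $V_n=E+p_n'+p_n^2$ converges to the potential of $H_1$ in $H^{-1}_{\loc}$.
\end{proof}

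Operators in the same unimodular spectral class have the same spectrum and, by \eqref{eqnR}, the same $|R|$. Since additions do not leave this class \cite{mk1}, we obtain McKean's conjecture in the following form.

\begin{corollary}\label{corMcKean}
For every operator of type \emph{(S)}, the potentials obtained from it by finitely many additions form a dense subset of its unimodular spectral class, with respect to $H^{-1}_{\loc}$. Two orbits have the same closure if and only if the two operators have the same spectrum and the same $\sqrt{\det dF}$.
\end{corollary}

\begin{remark}
The unrestricted closure of an orbit is in general larger than the unimodular class, since eigenvalues and reflection can escape to infinity. Theorem~\ref{thmMain} says exactly what is added. McKean works with smooth potentials. If the given potential is smooth, then so are all approximating ones, but our proof does not show that they can be made to converge in $C^\infty_{\loc}$.
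\end{remark}

The condition on the reflection coefficient is void if $|R^0|=1$ almost everywhere. By \eqref{eqnR}, this holds whenever one of $m^0_\pm$ is meromorphic, which is the setting of singular Weyl--Titchmarsh--Kodaira theory in \cite{ekt}.

\begin{corollary}
Suppose that $|R^0|=1$ almost everywhere, for example that the restriction of $H_0$ to one half-line has purely discrete spectrum. Then an operator $H_1$ of the same type is a limit of Darboux transforms of $H_0$ if and only if $\sigma(H_1)\subseteq\sigma(H_0)$.
\end{corollary}

For $V_0(x)=x^2$, this characterizes the potentials with spectrum in $\{1,3,5,\dots\}$, with no restriction on their behavior at infinity. For $V_0(x)=\E^x$ the spectrum is $[0,\infty)$, so this single orbit is dense among all nonnegative Schr\"odinger operators. At the other extreme, we get the following result without any regularity assumption on the spectrum.

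\begin{corollary}
Suppose that $R^0=0$ almost everywhere on $\sigma(H_0)$. Then an operator $H_1$ of the same type is a limit of Darboux transforms of $H_0$ if and only if $\sigma(H_1)\subseteq\sigma(H_0)$ and $H_1$ is reflectionless on $\sigma(H_0)$.
\end{corollary}

\end{document}
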